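\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{subsection}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Invariant graphs and Markov partitions without passing to an iterate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite invariant graphs are constructed in the Julia sets of all geometrically finite rational maps with connected Julia set, and for all expanding Thurston maps. The graphs are invariant under the map itself. The rational maps for which they can be chosen to persist under perturbation are characterised. It follows that every postcritically finite rational map is the subdivision map of a finite subdivision rule, and that every expanding Thurston map has a cellular Markov partition.
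\end{abstract}
\maketitle

\section{Construction of invariant graphs}

The main result of this paper is that a geometrically finite rational map with connected Julia set has an invariant finite graph in its Julia set, as does a Thurston map with suitable expansion (Theorem \ref{main}). No iterate is taken. The graph can be made to contain any finite invariant subset of the Julia set, and to follow every path in the Julia set as closely as we like. In Section \ref{s2} we find when it can also be made to persist under perturbation. In Section \ref{s3} we apply the theorem to postcritically finite maps, where it settles a problem of Bonk and Meyer and a conjecture of Cui, Gao and Zeng.

Distances on the sphere are spherical. A \emph{graph} is a finite union of points and arcs, in which the arcs, or \emph{edges}, meet only at endpoints. The \emph{faces} of a graph in the sphere are the components of its complement. A set $A$ is \emph{invariant} if $f(A)\subset A$. A rational map, always of degree at least two, is \emph{geometrically finite} if each critical point in its Julia set has finite orbit. A \emph{Thurston map} is a postcritically finite branched covering of the sphere of degree at least two. We use \emph{expanding} as in \cite{BM} and \emph{B\"ottcher expanding} as in \cite{BD,FPP}. The properties that we need are recalled in \ref{pfmain}.

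\begin{definition}
Let $X$ be a metric space with a given finite subset $Q$, and let $H,H'\subset X$. We say that $H'$ \emph{$\eps$-shadows} $H$ if, for every continuous map $\varphi$ from an abstract finite graph to $H$, there is a continuous map $\psi$ from the same graph to $H'$ with $d(\varphi,\psi)<\eps$ everywhere, and $\psi=\varphi$ at each vertex which $\varphi$ sends into $Q$.

A closed set $Z\subset X$ is \emph{nowhere separating} if $U\setminus Z$ is nonempty and connected for every nonempty connected open $U\subset X$.
\end{definition}

\begin{theorem}\label{main}
Let $f$ and $X$ be one of the following.
\begin{itemize}
\item[(a)] A geometrically finite rational map with connected Julia set $X$.
\item[(b)] An expanding Thurston map, with $X$ the whole sphere.
\item[(c)] A smooth B\"ottcher expanding Thurston map, with Julia set $X$.
\end{itemize}
Let $Q\subset X$ be finite and invariant. Then for every $\eps>0$ there is a connected graph $G$ which $\eps$-shadows $X$, such that
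\[Q\subset G\subset X,\qquad f(G)\subset G.\]
Moreover, let $Z\subset X\setminus Q$ be closed and invariant. Then $G$ can be chosen disjoint from $Z$, for every $\eps$, if and only if $f^{-n}(Z)$ is nowhere separating in $X$ for every $n\ge0$.
\end{theorem}

The closest earlier result for $f$ itself is that of Rees \cite[Theorem 1.1]{R}. It concerns rational maps with all critical points in the Fatou set, whose Fatou components have pairwise disjoint closed discs as closures, and it gives an invariant graph avoiding the periodic Fatou components. Theorem \ref{main} removes both hypotheses, for geometrically finite maps with connected Julia set. The maps of \cite{R} reappear in Corollary \ref{carpet}.

For iterates there is an extensive literature. Farrell and Jones \cite{FJ} treated expanding maps of surfaces. Cannon, Floyd and Parry \cite{CFP2} and Bonk and Meyer \cite{BM} treated postcritically finite maps with empty Fatou set, the latter for all expanding Thurston maps, and carpet Julia sets were treated in \cite{GHMZ}. Cui, Gao and Zeng proved that every high iterate of a postcritically finite rational map has an invariant graph through the postcritical set \cite{CGZ1}, and also one in the Julia set \cite{CGZ2}. Floyd, Parry and Pilgrim \cite{FPP} obtained graphs invariant up to isotopy for high iterates of B\"ottcher expanding maps. Graphs invariant under $f$ itself and containing the postcritical set were known for special classes, such as polynomials, most Latt\`es maps \cite{CFP3} and the cluster maps of \cite{CGZ2}. Whether the iterate can always be dispensed with is \cite[Problem 2]{BM} for expanding Thurston maps, and is conjectured in \cite{CGZ2} for these and for postcritically finite rational maps. Our proof uses none of these existence theorems.

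The faces of a connected invariant graph are finitely many open discs, and each component of the preimage of a face lies in a face. In this sense they form a \emph{Markov partition} for $f$.

\begin{corollary}\label{markov}
Each map in Theorem \ref{main} has a Markov partition bounded by a connected graph in $X$. Any finitely many given Fatou components can be made to lie in distinct faces. If $X$ is the sphere, the faces can be made arbitrarily small.
\end{corollary}

\begin{proof}
Choose points $a$ and $b$ in distinct Fatou components. As $X$ is locally connected (see \ref{pfmain}), the boundary of the first component is a closed path which is essential in the complement of $\{a,b\}$. For small $\eps$, so is a closed path in $G$ which shadows it. So $a$ and $b$ lie in different faces, and hence so do their Fatou components. If $X$ is the sphere and $d(a,b)>4\eps$, argue in the same way with the circle of radius $2\eps$ about $a$.
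\end{proof}

The proof of Theorem \ref{main} starts as in \cite{R}. We construct a graph $\Gamma$ invariant under an iterate, by the method of successive approximation of \cite{FJ,CFP2,BM}, and form the union $K$ of its images under $f$. This set is invariant, but its arcs may cross infinitely often. The idea of cutting $K$ at points where it is locally an arc, and replacing the pieces by trees, is due to Rees. The difficulty is that pulling back these replacements takes one outside $K$, where new crossings can arise.

We deal with this by first enlarging $K$ to a set which, away from finitely many points, is open in its own preimage. Such a set is easy to find for a second, much higher, iterate (Lemma \ref{enclose}). Unlike connected graphs, sets of this kind can be intersected, and this gives one for $f$ (Lemma \ref{descend}). A graph is then obtained from it by deletion alone (Lemma \ref{prune}).

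\subsection{Charts}\label{charts}
Until \ref{pfmain}, $X$ is any compact, connected, locally connected metric space with more than one point, and $f:X\to X$ is continuous, open and finite-to-one. We fix a closed invariant set $Z$ and a finite invariant set $Q\subset X\setminus Z$. Either may be empty. For standard facts about continua we refer to \cite{W1}.

A \emph{pullback of level $n$} of a connected set $A$ is a component of $f^{-n}(A)$. The map $f^n:f^{-n}(A)\to A$ is open and closed, with finite fibres. So there are finitely many pullbacks of level $n$, and each maps onto $A$. We say that $A$ has \emph{shrinking pullbacks} if their diameters tend uniformly to $0$ as $n\to\infty$.

A \emph{chart} is a connected open set $U\subset X\setminus Z$ with shrinking pullbacks, of one of two kinds. It is \emph{unmarked} if $U\cap Q=\emptyset$ and every pullback is mapped homeomorphically onto $U$. It is \emph{marked} if $U\cap Q=\{q\}$ and every pullback of level $n$ contains exactly one point of $f^{-n}(q)$. We make two assumptions.
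\begin{itemize}
\item[(A)] Each $x\in X\setminus Z$ lies in a chart $U$ with $U\cap Q\subset\{x\}$.
\item[(B)] $Z$ is nowhere separating, and has arbitrarily fine finite covers by connected open sets $U$ with shrinking pullbacks, with the following property. Each $U$ contains a connected graph $\Delta_U\subset U\setminus Z$, possibly a point, whose preimage in each pullback of $U$ is connected. The union of the $\Delta_U$ is a graph.
\end{itemize}

By (A), $f^n$ is a covering over $X\setminus(Z\cup Q)$. It follows that pullbacks of charts are charts, and that the preimage of a graph in $X\setminus Z$ is a graph. We always count the points of $Q$ on a graph among its vertices, and give its preimage the preimage of the vertex set. Each edge of the $n$th preimage is then mapped homeomorphically onto an edge. Since an edge is a finite union of arcs in charts, these lifted edges shrink uniformly as $n\to\infty$.

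A connected set $A$ is \emph{tame} in the chart $U$ if $U\cap Q\subset A\subset U$. In that case, for every pullback $U'$ of $U$ of level $n$,
\begin{equation}\label{tame}
U'\cap f^{-n}(A)\ \text{ is connected, and tame in }U'.
\end{equation}
An open tame set is itself a chart, so the charts in (A) can be taken arbitrarily small.

\begin{theorem}\label{abstract}
Assume \textup{(A)} and \textup{(B)}. For every $\eps>0$ there is a connected invariant graph $G$ with $Q\subset G\subset X\setminus Z$ which $\eps$-shadows $X$. It has an invariant vertex set.
\end{theorem}

Shadowing will always be checked by the next lemma.

\begin{lemma}\label{transfer}
Let $H$ be covered by compact sets $A_1,\dots,A_m$, and let $E_1,\dots,E_m$ be nonempty path-connected subsets of $H'$. Suppose that $A_j\cap Q\subset E_j$, that $\diam(A_j\cup E_j)<\eps$, and that $E_j$ meets $E_k$ whenever $A_j$ meets $A_k$. Then $H'$ $2\eps$-shadows $H$.
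\end{lemma}

\begin{proof}
Given $\varphi$, subdivide its domain until the image of each edge has diameter less than $\eps$, and less than the distance between any two disjoint $A_j$. For each vertex $t$, choose $A_j$ containing $\varphi(t)$, and choose $\psi(t)\in E_j$, with $\psi(t)=\varphi(t)$ if this point is in $Q$. If $A_j$ and $A_k$ are chosen for the ends of an edge, they meet. So $\psi$ extends over the edge as a path in $E_j\cup E_k$.
\end{proof}

\begin{lemma}\label{start}
Given $\eps>0$, there is a connected graph $\Gamma_0$ with $Q\subset\Gamma_0\subset X\setminus Z$ which $\eps$-shadows $X$, and such that, for every $\eta>0$, the graph $f^{-n}(\Gamma_0)$ $\eta$-shadows $X$ for all large $n$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many sets $U_j$ of diameter less than $\eps/2$, each of which is a chart, or is a set from (B) disjoint from $Q$. Let $\Delta_j$ be the graph from (B), or the marked point of a marked chart, or any point of an unmarked chart. Choose compact sets $A_j\subset U_j$ covering $X$. Cover $X$ by finitely many connected open sets $W$, so small that $W\subset U_j$ whenever $W$ meets $A_j$, and choose $a_W\in W\setminus Z$.

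Start with the graph formed by the $\Delta_j$ and the $a_W$. For each pair $W\subset U_j$ in turn, let $\Gamma$ be the graph so far, and take an arc $\alpha$ in $U_j\setminus Z$ from $a_W$ to $\Delta_j$. Only finitely many components of $\alpha\setminus\Gamma$ join different components of $\Gamma\cap U_j$. Add these to $\Gamma$. At the end we have a graph $\Gamma$ such that one component $E_j$ of $\Gamma\cap U_j$ contains $\Delta_j$ and all the $a_W$ with $W\subset U_j$.

For a pullback $U'$ of $U_j$ of level $n\ge0$, put $A'=U'\cap f^{-n}(A_j)$ and $E'=U'\cap f^{-n}(E_j)$. Each component of $E'$ maps onto $E_j$, and so meets the connected set $U'\cap f^{-n}(\Delta_j)$. Hence $E'$ is connected. It contains $A'\cap Q$. If two of the sets $A'$ meet at $x$, choose $W$ containing $f^n(x)$. The pullback of $W$ containing $x$ contains a preimage of $a_W$, and this lies in both of the corresponding sets $E'$. In particular, all the $E_j$ lie in one component $\Gamma_0$ of $\Gamma$. Now apply Lemma \ref{transfer}.
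\end{proof}

\subsection{Markov pairs}
Let $F$ be an iterate of $f$. A point $v$ of a continuum $C$ is an \emph{end} of $C$ if it has arbitrarily small relatively open neighbourhoods in $C$ with at most one boundary point.

\begin{definition}
Let $Y$ be a nondegenerate continuum with $Q\subset Y\subset X\setminus Z$, and let $V\subset Y\setminus Q$ be finite. The components of $Y\setminus V$ are called \emph{open cells}, and their closures \emph{cells}. We call $(Y,V)$ a \emph{Markov pair for $F$} if the following hold.
\begin{itemize}
\item[(M1)] $F(Y)\subset Y$ and $F(V)\subset V$.
\item[(M2)] There are finitely many cells, and each lies in a chart.
\item[(M3)] Each component of $F^{-1}(Y\setminus V)$ which meets $Y$ is contained in $Y$.
\item[(M4)] Each point of $V$ is an end of every cell containing it.
\end{itemize}
\end{definition}

We shall use ends through the following observation. If $O$ is relatively open in $C$ and has at most one boundary point, then
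\begin{equation}\label{trim}
A\setminus O\ \text{ is a continuum or empty, for every continuum }A\subset C.
\end{equation}
Indeed, a separation of $A\setminus O$ would give one of $A$, on adding $A\cap O$ to the part containing the boundary point.

\begin{lemma}\label{prune}
Let $(Y,V)$ be a Markov pair for $F$. There is a connected $F$-invariant graph $G\subset Y$, with an $F$-invariant vertex set, such that $G\cap C$ is connected and contains $C\cap(V\cup Q)$ for every cell $C$.
\end{lemma}

\begin{proof}
We write $f$ for $F$. The \emph{open $n$-cells} are the components of $Y\setminus f^{-n}(V)$, and the \emph{$n$-cells} are their closures. By (M3) and induction, the open $n$-cells are exactly the level $n$ pullbacks of open cells which meet $Y$. They are open in $Y$, any two of any levels are nested or disjoint, and they shrink as $n\to\infty$. Since $f^n$ is locally injective at points of $f^{-n}(V)$, each such point is an end of every $n$-cell containing it.

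\smallskip\noindent\emph{Step 1. We may assume that all cells are tame.}
For $q\in Q$, let $D_q$ be the open cell containing $q$, and let $D=\bigcup D_q$. Each $\overline{D_q}$ is tame. The compact set $Y\setminus D$ is disjoint from $Q$. So we can fix $n$ such that every $n$-cell in $Y\setminus D$ lies in an unmarked chart. Let $V^*$ be the set of points of $Y\cap f^{-n}(V)$ whose forward orbits never lie in $D$. It is invariant and contains $V$.

Let $v\in(Y\cap f^{-n}(V))\setminus V^*$, and let $i$ be least with $f^i(v)\in D$. Then $i<n$. Let $D'$ be the open $i$-cell containing $v$, which is a pullback of some $D_q$. A boundary point $w$ of $D'$ has $f^j(w)\in V$ for $j\ge i$. If $f^j(w)\in D$ for some $j<i$, then the open $j$-cell containing $w$ contains $D'$, contrary to the choice of $i$. So $w\in V^*$, and $D'$ is a component of $Y\setminus V^*$.

Every other component of $Y\setminus V^*$ is an open $n$-cell, and is either some $D_q$ or disjoint from $D$. Hence $(Y,V^*)$ is a Markov pair with tame cells. Each old cell is a connected union of new ones, so it suffices to treat $(Y,V^*)$, which we rename $(Y,V)$. All $n$-cells are now tame, and are pullbacks of cells.

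\smallskip\noindent\emph{Step 2. Deletion.}
For a finite family of sets and a finite set $S$, the \emph{incidence graph} joins each set of the family to each point of $S$ which it contains. For each cell $C$, the incidence graph of the $1$-cells in $C$ with $C\cap f^{-1}(V)$ is connected. Choose a spanning tree in it. For each omitted edge $(C',v)$, delete from $C'$ a relatively open neighbourhood of $v$ with at most one boundary point. Take these neighbourhoods so small that those in $C'$ have disjoint closures, each containing no other point of $f^{-1}(V\cup Q)$. Let $C''$ be what remains of $C'$. The incidence graph of the sets $C''$ in $C$ is the spanning tree. Put
\[Y_0=Y,\qquad Y_{n+1}=f^{-1}(Y_n)\cap\bigcup C''.\]
These sets decrease. We claim that $Y_n\cap C$ is a continuum containing $C\cap(V\cup Q)$, for every cell $C$. If this holds for $n$, then $C'\cap f^{-1}(Y_n)$ is a continuum by \eqref{tame}, and it contains $C'\cap f^{-1}(V\cup Q)$. By \eqref{trim}, $C''\cap f^{-1}(Y_n)$ is a continuum. These continua are joined along the spanning tree, which proves the claim for $n+1$.

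So $T_C=\bigcap_nY_n\cap C$ is a continuum containing $C\cap(V\cup Q)$, and
\begin{equation}\label{selfsim}
T_C=\bigcup_{C'\subset C}C''\cap f^{-1}(T_{f(C')}),
\end{equation}
where each set in the union is a continuum.

\smallskip\noindent\emph{Step 3. Each $T_C$ is a dendrite.}
We show by induction that $T_C$ is a finite union of continua, which we call pieces, lying in distinct $n$-cells, whose incidence graph with $T_C\cap f^{-n}(V)$ is a tree. For $n=0$ there is one piece.

Assume the statement for $n$. Let $C'$ be a $1$-cell, and pull back to $C'$ the pieces of $T_{f(C')}$. A point of $Q$ lies in only one $n$-cell. So each piece either contains the marked point of $f(C')$, and then has just one pullback in $C'$, or lies in an unmarked chart, and then lifts homeomorphically. Thus the incidence graph upstairs covers the tree downstairs, except possibly over one vertex, which has a single preimage. It is therefore a tree. Its pieces lie in distinct $(n+1)$-cells, by \eqref{tame}. On intersecting with $C''$, each piece remains a continuum or vanishes, by \eqref{trim}. The incidence graph becomes a connected subgraph, so is still a tree. By \eqref{selfsim} these trees are joined along the spanning tree, and the induction is complete.

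Thus $T_C$ is a finite union of arbitrarily small continua, and so is locally connected. A simple closed curve in $T_C$ would lie in a single piece for every $n$, which is impossible. So $T_C$ is a dendrite.

\smallskip\noindent\emph{Step 4. The graph.}
Let $G$ be the union, over all cells $C$, of the finite trees spanned in $T_C$ by $C\cap(V\cup Q)$. This is a connected graph. Take an arc in $T_C$ with endpoints in $V\cup Q$, and cut it at the points of $f^{-1}(V\cup Q)$. Each subarc lies in one $1$-cell $C'$. The map $f$ sends it into the dendrite $T_{f(C')}$, is locally injective on its interior, and sends its endpoints into $V\cup Q$. Its image is therefore the arc in the dendrite between the images of the endpoints, which lies in $G$. So $f(G)\subset G$. A branch point of $G$ is mapped to a branch point or into $Q$, so $V\cup Q$ and the branch points form an invariant vertex set.
\end{proof}

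\subsection{Subdivisions}\label{subdiv}
We now prepare to construct Markov pairs for iterates. Let $K\supset Q$ be a connected union of finitely many connected graphs $\Gamma_i\subset X\setminus Z$, each with at least one edge. The $\Gamma_i$ may intersect in any way. An arc in $K$ is \emph{free} if, for each $i$, it is disjoint from $\Gamma_i$ or lies in the interior of an edge of $\Gamma_i$. Near an interior point of a free arc, $K$ coincides with the arc. Such points are called \emph{free points}. Considering one $\Gamma_i$ at a time, we see that every subarc of an edge contains a free arc (compare \cite{R}).

A \emph{subdivision} of $K$ is a finite nonempty set $V$ of free points, called \emph{joints}, such that the closures of the components of $K\setminus V$, called \emph{cells}, are tame and of two kinds. The \emph{links} are arcs in unmarked charts. They occur in disjoint chains of three, each chain lying in the interior of a free arc. The other cells are pairwise disjoint, and are called \emph{hubs}. Thus each joint lies in exactly two cells, at least one of them a link. Two cells share at most one joint, no three cells meet pairwise, and a link meets at most one hub.

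There are subdivisions with arbitrarily small cells, in which any finitely many given free points are joints between two links. To see this, note that the set $K_0$ of points which are not free is compact, and nowhere dense in each edge. So it is totally disconnected. The components of $K\setminus K_0$ are disjoint open subarcs of edges, and only finitely many have diameter greater than a given $\delta$. Cut these into finitely many pieces of diameter at most $\delta$. A component of what remains of $K$ is one of these pieces, or is within $\delta$ of a $\delta$-chain-connected subset of $K_0$. So the components are uniformly small when $\delta$ is small. Cut also at the given points. The components containing points of $Q$ now have tame closures. The others are at positive distance from $Q$, and we cut them further until their closures lie in unmarked charts. Finally, replace each cutting point by four nearby points on a free arc, keeping the original point as the second.

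For each cell $C$ choose a chart $U_C$ in which it is tame. For each joint $v\in C\cap D$ choose a connected open neighbourhood $W_v\subset U_C\cap U_D$. Then choose continua $B_C\subset U_C$, with $C$ in the interior of $B_C$, so close to the cells that $B_C\cap B_D$ is empty if $C\cap D$ is, and lies in $W_v$ if $C\cap D=\{v\}$. The \emph{mesh} is the largest diameter of a set $B_C$, and can be made arbitrarily small. Lastly, choose small disjoint free arcs $I_v$, with $v$ in the interior of $I_v$, and with $I_v$ in the interior of $B_C\cap B_D$. If these arcs are small enough, each joint $v$ can be moved within the interior of $I_v$ without changing the sets $U_C$, $W_v$, $B_C$, or their properties.

By \emph{$n$-cells}, \emph{$n$-links} and \emph{$n$-hubs} we now mean level $n$ pullbacks of cells, links and hubs. If $C'$ is an $n$-cell over $C$, then $U_{C'}$ and $B_{C'}$ denote the pullbacks of $U_C$ and $B_C$ containing it. We record the following property.
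\begin{itemize}
\item[(P)] Let $C'\ne D'$ be $n$-cells over $C$ and $D$. If $B_{C'}$ meets $B_{D'}$, then $C\ne D$, the sets $C'$ and $D'$ meet in exactly one point, and $f^n$ maps $B_{C'}\cap B_{D'}$ bijectively onto $B_C\cap B_D$.
\end{itemize}
Indeed $C\ne D$ by \eqref{tame}, so $C$ and $D$ share a joint $v$. A point of $B_{C'}\cap B_{D'}$ lies in a pullback of $W_v$, which is contained in $U_{C'}\cap U_{D'}$ and maps onto $W_v$. Since $C$ or $D$ is a link, $f^n$ is injective on $U_{C'}\cap U_{D'}$. Property (P) now follows from \eqref{tame}.

\begin{lemma}\label{glue}
Let $F=f^L$. Suppose that to each cell $C$ of a subdivision is assigned a set $S(C)$ of $L$-cells, such that the following hold.
\begin{itemize}
\item[(S1)] The union of $S(C)$ is connected and contains $C\cap Q$, and $B_{C'}\subset B_C$ for all $C'\in S(C)$.
\item[(S2)] If distinct cells $C$ and $D$ meet, then exactly one pair $(C',D')\in S(C)\times S(D)$ has $C'\cap D'\ne\emptyset$. It consists of two distinct $L$-links.
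\end{itemize}
Then there is a Markov pair $(Y,\widehat V)$ for $F$ with one cell $\widehat C$ for each $C$, such that $C\cap Q\subset\widehat C\subset B_C$, and $\widehat C$ meets $\widehat D$ exactly when $C$ meets $D$. If every $C$ is covered by $S(C)$, then $K\subset Y$.
\end{lemma}

\begin{proof}
Define decreasing sequences of compact sets by
\[C^0=B_C,\qquad C^{k+1}=\bigcup_{C'\in S(C)}U_{C'}\cap F^{-1}\bigl((FC')^k\bigr).\]
By induction, using \eqref{tame} and (P), each $C^k$ is a continuum containing $C\cap Q$, and $C^k$ meets $D^k$ whenever $C$ meets $D$. The same then holds for $\widehat C=\bigcap_kC^k$. If every $C$ is covered by $S(C)$, induction also gives $C\subset\widehat C$. For any $L$-cell $C'$, let $\widehat{C'}$ be the pullback of $\widehat{FC'}$ in $U_{C'}$. Then $\widehat C$ is the union of the $\widehat{C'}$ with $C'\in S(C)$. So $Y=\bigcup\widehat C$ is an $F$-invariant continuum.

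Let $C\cap D=\{v\}$, and let $(C',D')$ be the pair in (S2). By (P), $C^{k+1}\cap D^{k+1}$ is the lift of $(FC')^k\cap(FD')^k$ under the homeomorphism $F:B_{C'}\to B_{FC'}$. Define $E_k(C,D)\subset B_C$ by letting $E_0(C,D)=B_C$, and letting $E_{k+1}(C,D)$ be the lift of $E_k(FC',FD')$ under this homeomorphism. Then $E_k(C,D)$ contains $C^k\cap D^k$, and is a level $kL$ pullback of one of the sets $B$. So $\widehat C\cap\widehat D$ is a single point $\widehat v$. The set $\widehat V$ of these points is $F$-invariant and disjoint from $Q$. Different joints give different points, because no three cells meet pairwise. Each $\widehat C$ is nondegenerate, because it contains a lift of $\widehat A$ for some link $A$, and $\widehat A$ contains two points of $\widehat V$.

Next we construct relatively open neighbourhoods $O_k(C,D)\subset E_k(C,D)$ of $\widehat v$ in $\widehat C$, with at most one boundary point, and containing no other point of $\widehat V$. If $C$ is a link, let $O_0(C,D)$ be $\widehat C$ with its other point of $\widehat V$ removed. For any $C$, let $O_{k+1}(C,D)$ be the lift to $\widehat{C'}$ of $O_k(FC',FD')$. This is defined, since $FC'$ is a link. It contains no point of $F^{-1}(\widehat V)$ except $\widehat v$. By (P) and (S2), it is therefore disjoint from the other sets $\widehat{C''}$ with $C''\in S(C)$. So it is open in $\widehat C$, with the same boundary as in $\widehat{C'}$.

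Hence $\widehat v$ is an end of $\widehat C$. By \eqref{trim}, $\widehat C\setminus\widehat V$ is connected, so the $\widehat C$ are the cells of $(Y,\widehat V)$. The components of $F^{-1}(Y\setminus\widehat V)$ are the sets $\widehat{C'}\setminus F^{-1}(\widehat V)$, and $Y\setminus F^{-1}(\widehat V)$ is a union of some of them. This gives (M3).
\end{proof}

\begin{proposition}\label{iterate}
Theorem \ref{abstract} holds with $f$ replaced by some iterate $f^N$, depending on $\eps$.
\end{proposition}

\begin{proof}
Take $\Gamma_0$ from Lemma \ref{start}, with $\eps$ small enough for $\Gamma_0$ to have an edge, and a subdivision of $K=\Gamma_0$ of mesh less than $\eps$. Remove the interiors of the arcs $I_v$ from each cell $C$, leaving disjoint continua $C^-$. For large $N$ there is a map $\psi:\Gamma_0\to f^{-N}(\Gamma_0)$ which fixes $Q$ and is as close as we like to the inclusion. The sets $B_{C'}$ of level $N$ are then also as small as we like.

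Let $S_0(C)$ be the set of $N$-cells meeting $\psi(C^-)$. For each joint $v\in C\cap D$, choose among the $N$-cells meeting $\psi(I_v)$ a shortest chain $C_1',\dots,C_m'$, in which consecutive members meet, $C_1'$ meets a member of $S_0(C)$, and $C_m'$ meets a member of $S_0(D)$. By minimality, no other members of the chain meet each other, or $\bigcup S_0(C)$, or $\bigcup S_0(D)$. For large $N$ we have $m\ge4$. Hubs are disjoint and a link meets at most one hub, so there are two consecutive $N$-links $C_i'$ and $C_{i+1}'$. Assign $C_1',\dots,C_i'$ to $C$ and the rest to $D$. Let $S(C)$ consist of $S_0(C)$ and all the cells so assigned to $C$.

For large $N$, cells chosen near disjoint members of the finite family $\{C^-,I_v\}$ are disjoint. So (S1) and (S2) hold. Lemmas \ref{glue} and \ref{prune} give an $f^N$-invariant graph $\Gamma$. By Lemma \ref{transfer}, applied to the sets $C$ and $\Gamma\cap\widehat C$, the graph $\Gamma$ $2\eps$-shadows $\Gamma_0$. So it $3\eps$-shadows $X$, and $\eps$ was arbitrary.
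\end{proof}

From now on assume $Q\ne\emptyset$, and let $\Gamma$ and $N$ be as in Proposition \ref{iterate}. Put
\[\Gamma_i=f^i(\Gamma)\quad(0\le i<N),\qquad K=\bigcup_i\Gamma_i.\]
Each $\Gamma_i$ is a union of edges of $f^{i-N}(\Gamma)$, and we take these as its edges. Both $\Gamma_i$ and its vertex set are $f^N$-invariant. So $\Gamma_i$ is a union of edges of $f^{-L}(\Gamma_i)$ whenever $N$ divides $L$. The set $K$ is $f$-invariant and disjoint from $Z$. It is connected, since each $\Gamma_i$ meets $Q\subset\Gamma$.

\begin{lemma}\label{enclose}
Given $\eps>0$, there are an integer $L$ and a Markov pair $(Y,V)$ for $f^L$ with $K\subset Y$, whose cells have diameter less than $\eps$.
\end{lemma}

\begin{proof}
In each edge $e$ of each $\Gamma_i$, choose a free arc $J_e$ and an interior point $z_e$ of $J_e$. Choose $\rho<\eps$ with $0<2\rho<d(z_e,K\setminus J_e)$ for all $e$. For each $u\in K$, choose a chart $U_u$ as in (A), of diameter less than $\rho$. Choose an open neighbourhood $N_u\subset U_u$ of $u$ so small that, for each $i$, every point of $\Gamma_i\cap N_u\setminus\{u\}$ is joined to $u$ by an arc in $\Gamma_i\cap U_u$ containing no vertex of $\Gamma_i$ except possibly $u$. Finitely many $N_u$ cover $K$, and we use only these.

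Take a subdivision of $K$ in which each $z_e$ is a joint between two links. Take its mesh less than $\rho$, and so small that $B_C\cup B_D$ lies in some $N_u$ whenever $C$ meets $D$. For each joint $v$, fix $i=i(v)$ with $I_v\subset\Gamma_i$, and an arc $I_v^-$ containing $v$ in the interior of $I_v$. Let $L$ be a large multiple of $N$, and $F=f^L$.

\smallskip\noindent\emph{Moving the joints.}
For large $L$, each $I_v^-$ contains an edge $e'$ of $F^{-1}(\Gamma_{i(v)})$. It is mapped homeomorphically onto an edge $e=e(v)$ of $\Gamma_{i(v)}$. The inverse restricts to a map $\sigma_v:I_{z_e}\to e'$. The map $(t_v)\mapsto(\sigma_v(t_{z_{e(v)}}))$ of the cube $\prod I_v$ to itself has a fixed point. Move the joints to its coordinates, keeping their names. We now have
\[v\in e'\subset I_v^-,\qquad F(v)=z_{e(v)},\qquad d(z_e,K\setminus J_e)>\rho.\]
Let $V_0$ be the set of joints. Let $S(C)$ be the set of $L$-cells meeting $C\setminus F^{-1}(V_0)$. These cover $C$, since $K\subset F^{-1}(K)$. The sets $B_C$ do not depend on $L$, and $C$ stays in a fixed compact subset of the interior of $B_C$. So (S1) holds for large $L$.

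\smallskip\noindent\emph{Verification of \textup{(S2)}.}
Let $C\cap D=\{v\}$, and write $i=i(v)$ and $e=e(v)$. The two $L$-cells containing $v$ are $L$-links in $e'$, one in $S(C)$ and one in $S(D)$. We must show that there is no other intersecting pair.

Suppose that $C'\in S(C)$ meets $D'\in S(D)$. Choose $x\in C\cap C'$ and $y\in D\cap D'$ outside $F^{-1}(V_0)$. For large $L$ these points are so close together that they lie in $I_v$, on opposite sides of $v$. Let $[x,y]$ be the subarc of $I_v$ between them. Now $FC'\cup FD'$ lies in some $N_u$. So $C'\cup D'$ lies in a level $L$ pullback $U'$ of $U_u$, which contains just one preimage $u'$ of $u$.

If $x\ne u'$, lift from $x$ the arc in $\Gamma_i\cap U_u$ which joins $F(x)$ to $u$. The lift ends at $u'$, and lies in an edge of $F^{-1}(\Gamma_i)$ which has $x$ in its interior. That edge is contained in $\Gamma_i$. The same applies to $y$. So $x$ and $y$ lie in a connected subset of $\Gamma_i\cap U'$. For large $L$ the set $U'$ is very small, and $I_v$ lies in the interior of an edge of $\Gamma_i$. So this connected subset contains $[x,y]$.

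Thus $U_u$ contains $F([x,y])$, and in particular $z_e$. By the choice of $\rho$, we have $K\cap U_u\subset J_e$. It follows that $[x,y]\subset e'$, and that $FC'$ and $FD'$ are subarcs of $J_e$ on opposite sides of $z_e$. As they meet, they are the two links at $z_e$. So $C'$ and $D'$ are the two $L$-links at $v$.

Lemma \ref{glue} now gives the required pair.
\end{proof}

The next lemma is the one which removes the iterate.

\begin{lemma}\label{descend}
Let $(Y,V)$ be a Markov pair for $f^L$ with $K\subset Y$. Then there is a Markov pair $(Y_*,V_*)$ for $f$ with $K\subset Y_*\subset Y$, each of whose cells lies in a cell of $(Y,V)$.
\end{lemma}

\begin{proof}
Put
\[V'=\bigcup_{i=0}^{L-1}f^{-i}(V),\qquad A_0=\bigcap_{i=0}^{L-1}f^{-i}(Y).\]
The set $V'$ is finite, $f$-invariant and disjoint from $Q$. The set $A_0$ contains $K$, since $K$ is $f$-invariant.

For a compact set $A\supset K$, let $\Phi(A)$ be the union of the closures of those components of $f^{-1}(A\setminus V')$ which meet $K$. Since $K$ is a finite union of arcs, $K\setminus f^{-1}(V')$ is dense in $K$ and has finitely many components. So only finitely many components occur in $\Phi(A)$, and $\Phi(A)$ is a continuum containing $K$. Clearly $\Phi$ preserves inclusions.

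We have $\Phi(A_0)\subset A_0$. For let $E$ be a component of $f^{-1}(A_0\setminus V')$ which meets $K$. Then $E\subset f^{-i}(Y)$ for $1\le i\le L$. Also, $E$ is a connected subset of $f^{-L}(Y\setminus V)$ which meets $Y$. So $E\subset Y$ by (M3), and hence $E\subset A_0$.

Let $Y_*$ be the intersection of all compact sets $A\supset K$ with $\Phi(A)\subset A$. Then $Y_*\subset A_0$ and $\Phi(Y_*)\subset Y_*$. So $\Phi(Y_*)$ is itself one of these sets, and
\[\Phi(Y_*)=Y_*.\]
Put $V_*=V'\cap Y_*$. The last equation shows that $Y_*$ is an $f$-invariant continuum, and that $Y_*\setminus f^{-1}(V')$ is a finite union of components of $f^{-1}(Y_*\setminus V_*)$. This gives (M1) and (M3), and shows that there are finitely many cells.

Let $C$ be a cell of $(Y_*,V_*)$, and let $0\le i<L$. The corresponding open cell is mapped by $f^i$ into $Y\setminus V$, so $f^i(C)$ lies in a cell of $(Y,V)$. The case $i=0$ gives (M2) and the last assertion of the lemma. If $v\in C\cap V_*$, choose $i$ with $f^i(v)\in V$. Then $f^i$ embeds a neighbourhood of $v$ in $C$ into a cell of which $f^i(v)$ is an end. So $v$ is an end of $C$, which is (M4).
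\end{proof}

\subsection{Proof of Theorem \ref{abstract}}
If $Q$ is empty, the vertex set in Proposition \ref{iterate} contains a periodic point. Its orbit is disjoint from $Z$, and (A) and (B) still hold if we take this orbit as $Q$. So we may assume $Q\ne\emptyset$.

Take $\Gamma$ from Proposition \ref{iterate}, $\eps$-shadowing $X$. Lemmas \ref{enclose} and \ref{descend} give a Markov pair $(Y_*,V_*)$ for $f$ with $\Gamma\subset Y_*$, whose cells have diameter less than $\eps$. Lemma \ref{prune} gives a connected invariant graph $G$ with $Q\subset G\subset Y_*$. By Lemma \ref{transfer}, applied to the sets $C$ and $G\cap C$, the graph $G$ $2\eps$-shadows $Y_*$. So it $3\eps$-shadows $X$. \qed

\subsection{Proof of Theorem \ref{main}}\label{pfmain}
In each case $f^{-1}(X)=X$, so $f:X\to X$ is open and finite-to-one. In case (a), $X$ is locally connected by the theorem of Tan and Yin \cite{TY}.

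In case (c) we use the following facts from \cite[Section 2]{FPP} and \cite{BD}. The Julia set is connected. Every Fatou component is eventually periodic. The periodic ones have parametrisations by the unit disc in which $f$ has the form $z\mapsto z^k$, and these extend continuously to the closed disc. The complement of the periodic components is covered by finitely many open sets, the components of whose iterated preimages shrink uniformly.

The parametrisations lift to all Fatou components, so these have locally connected boundaries. A nonperiodic Fatou component is a finite union of connected sets with shrinking pullbacks, and its pullbacks have bounded degree over it, so they shrink too. Hence the diameters of the Fatou components tend to $0$, and $X$ is locally connected \cite[Lemma 19.5]{M}.

\smallskip\noindent\emph{Necessity.}
An invariant graph disjoint from $Z$ is disjoint from $f^{-n}(Z)$. Suppose that there are such graphs for all $\eps$. Then $f^{-n}(Z)$ has empty interior. Let $U\subset X$ be connected and open. Two points of $U\setminus f^{-n}(Z)$ are joined by a path in $U$. Shadow this path in a graph, with small $\eps$, and join the new endpoints to the old ones by short paths. The result lies in $U\setminus f^{-n}(Z)$, which is therefore connected.

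\smallskip\noindent\emph{Sufficiency.}
This includes the first assertion, by taking $Z=\emptyset$. Let $P$ be the finite set of points $f^n(c)$, where $n\ge1$ and $c\in X$ is critical. Replacing $Z$ by some $f^{-m}(Z)$, we may assume that each point of $P$ either lies in $Z$ or is never mapped into $Z$. Add the points of the second kind to $Q$.

We claim that each $x\in X$ has arbitrarily small connected open neighbourhoods $U$ in $X$ with shrinking pullbacks, such that each pullback of level $n$ contains exactly one point of $f^{-n}(x)$, and is mapped homeomorphically if $x\notin P$. This will give (A).

In case (a) there are no rotation domains, and critical orbits accumulate on $X$ only at parabolic points. So, in all cases, a point $x$ which is not parabolic lies in a small disc $D$ containing no postcritical point except possibly $x$. The pullbacks of $D$ are discs, branched at most over $x$. They shrink, if $D$ is small enough. In case (b) this is \cite[Proposition 6.4]{BM}, and in case (c) it was recalled above. In case (a) their degrees are bounded, and we use the shrinking lemma \cite{LM}: pullbacks of bounded degree of a disc which is not in a rotation domain shrink uniformly over its compact subsets. Any small connected open neighbourhood $U\subset X\cap D$ of $x$ will do.

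Now let $x$ be parabolic. Critical orbits approach $x$ along the attracting directions, while near $x$ the Julia set lies in thin sectors about the repelling directions \cite[\S10]{M}. Let $D$ be the union of $x$ and small disjoint open sectors of this kind, containing no postcritical point. Each sector lifts univalently, and each lift has one preimage of $x$ in its closure. So a small connected open neighbourhood $U\subset X\cap D$ of $x$ has the required mapping properties.

Its pullbacks along the parabolic cycle stay small, and shrink to the cycle. Any other pullback leaves the cycle after some number $m$ of steps. It then lies in a small neighbourhood of one of finitely many nonparabolic points, whose pullbacks shrink. If the number of remaining steps is large, the pullback is therefore small. If that number is bounded and the level is large, then $m$ is large, and again the pullback is small. This proves the claim.

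It remains to check (B). For $x\in Z\setminus P$, take $\Delta_U$ to be any point of $U\setminus Z$. For $x\in Z\cap P$, choose a critical point $c$ with $f^n(c)=x$, and let $U'$ be the level $n$ pullback of $U$ containing $c$. By hypothesis, $U'\setminus f^{-n}(Z)$ is connected and dense in $U'$. If $x$ were parabolic, this set would meet at least two lifts of sectors, and be disconnected. So $x$ is not parabolic, and $D$ is a disc.

A path in $U'\setminus f^{-n}(Z)$ between two points with the same image projects to a loop in $U\setminus Z$ with nonzero winding number about $x$. The image of this loop contains a simple closed curve $\Delta_U$ surrounding $x$. Its preimage in each pullback of $D$ is connected. Taking disjoint sets $U$ for the points of $Z\cap P$, we obtain (B), and Theorem \ref{abstract} applies. \qed

\section{Persistence of the partition}\label{s2}

Call an invariant graph $G$ of a rational map $f$ \emph{hyperbolic} if some iterate of $f$ is expanding on $G$ in the spherical metric. Such a graph persists. For $g$ near $f$ among rational maps of the same degree, there is a holomorphic motion $h_g$ of $G$ with $h_g\circ f=g\circ h_g$ \cite[\S1]{S}. On a smaller neighbourhood it extends to the sphere \cite{BR}. So $h_g(G)$ is a $g$-invariant graph, and its faces form a Markov partition which varies isotopically with $g$, as in \cite[Section 2]{R}.

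An invariant graph in the Julia set which is disjoint from the closure of the postcritical set is hyperbolic. For discs of a fixed radius centred on it have univalent pullbacks, which shrink, so the derivatives of the inverse branches at the centres tend uniformly to $0$.

A \emph{local cut point} of a set $J$ is a point $x$ such that $U\setminus\{x\}$ is disconnected for some connected open neighbourhood $U$ of $x$ in $J$.

\begin{theorem}\label{persist}
Let $f$ be a geometrically finite rational map with connected Julia set $J$. The following are equivalent.
\begin{enumerate}
\item No critical point and no parabolic point of $f$ is a local cut point of $J$.
\item For every $\eps>0$ there is a connected hyperbolic invariant graph in $J$ which $\eps$-shadows $J$.
\end{enumerate}
\end{theorem}

\begin{proof}
A hyperbolic graph contains no critical or parabolic point. So (2) implies (1), by the argument for necessity in \ref{pfmain}.

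Assume (1), and let $Z$ be the finite set formed by the forward orbits of the critical points in $J$ and of the parabolic points. Every preimage of a local cut point is a local cut point, as we see by pulling back a small neighbourhood. So $Z$ contains no local cut point. A preimage of a point which is not a local cut point is not one either: this is clear for a noncritical preimage, and is assumed for a critical one. So every $f^{-n}(Z)$ is nowhere separating. Theorem \ref{main} gives graphs in $J\setminus Z$, and these are disjoint from the closure of the postcritical set.
\end{proof}

\begin{corollary}\label{carpet}
Let $f$ be geometrically finite, with Julia set $J$ a Sierpi\'nski carpet or the whole sphere. For every $\eps>0$ there is a connected hyperbolic invariant graph which $\eps$-shadows $J$, and which is disjoint from the closure of every Fatou component and from any given finite invariant set.
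\end{corollary}

\begin{proof}
Let $Z$ be the union of the part of the given set in $J$, the boundaries of the periodic Fatou components, and the finite set used in the last proof. Each $f^{-n}(Z)$ is a finite union of points and peripheral circles. Points and peripheral circles are nowhere separating in the standard carpet, and hence in every carpet \cite{W2}. Points are nowhere separating in the sphere. So Theorem \ref{main} applies. The graph is disjoint from every $f^{-n}(Z)$, and so from the closure of every Fatou component.
\end{proof}

The maps of \cite[Theorem 1.1]{R} are those in Corollary \ref{carpet} with no critical point in $J$. Theorem \ref{abstract} also applies to some maps which are not geometrically finite.

\begin{theorem}\label{cantor}
Let $f$ be a rational map whose Julia set is the sphere. Suppose that the closure $Z$ of the postcritical set is totally disconnected, and that every point has a neighbourhood with shrinking pullbacks. Then $f$ has connected hyperbolic invariant graphs with arbitrarily small faces.
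\end{theorem}

By Ma\~n\'e's theorem \cite{Ma}, the shrinking hypothesis holds if no critical point is recurrent.

\begin{proof}
Condition (A) holds with $Q=\emptyset$, and $Z$ is nowhere separating. Cover $Z$ by finitely many small Jordan domains $U$ with disjoint closures. Let $\Delta_U\subset U$ be a simple closed curve surrounding $Z\cap U$. If $U$ is small enough, all its pullbacks are so small that each contains at most one critical value of $f$. By induction they are all simply connected. The annulus between $\Delta_U$ and $\partial U$ is disjoint from $Z$, so $\Delta_U$ has connected preimage in each pullback. Thus (B) holds. Apply Theorem \ref{abstract} and the proof of Corollary \ref{markov}.
\end{proof}

We do not know whether the hypothesis on $Z$ in Theorem \ref{cantor} can be omitted.

\section{Subdivision rules for postcritically finite maps}\label{s3}

A Thurston map $f$ is the \emph{subdivision map of a finite subdivision rule} \cite{CFP1} if the sphere has a cell structure, with at least three vertices on each face, which is subdivided by a second cell structure whose open cells are mapped by $f$ homeomorphically onto open cells of the first. The first part of the next theorem is the conjecture of \cite{CGZ2} on postcritically finite rational maps.

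\begin{theorem}\label{fsr}
Let $f$ be a postcritically finite rational map, or a smooth B\"ottcher expanding Thurston map, with Julia set $J$. Let $P$ be a finite invariant set containing the postcritical set.
\begin{enumerate}
\item There is a connected invariant graph $G\subset J$ containing $P\cap J$, each of whose faces contains at most one point of $P$.
\item There is a connected invariant graph containing $P$, and $f$ is the subdivision map of a finite subdivision rule.
\end{enumerate}
\end{theorem}

\begin{proof}
A Fatou component contains just one point with finite orbit, its centre. So (1) follows from Theorem \ref{main} and Corollary \ref{markov}.

For (2), choose the closed internal ray of angle $0$ in each periodic Fatou component. By successive lifts, choose one closed internal ray from each of the other points of $P\setminus J$, so that $f$ maps chosen rays to chosen rays. Apply Theorem \ref{main}, with $Q$ the union of $P\cap J$ and the landing points. Adding the rays to $G$ gives a connected invariant graph $G^+\supset P$, with an invariant vertex set containing $P$.

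The boundary of each face of $G^+$ contains an arc of $G$, and iterated preimages of vertices are dense in $G$. So we can enlarge the vertex set, keeping it invariant, until each face has at least three vertices. The open edges and faces contain no critical values, and so lift homeomorphically. Hence $G^+$ and $f^{-1}(G^+)$ give the two cell structures.
\end{proof}

The next corollary removes the iterate from the main theorem of \cite{FPP}.

\begin{corollary}
Let $f$ be a Thurston map. If its orbifold does not have signature $(2,2,2,2)$, suppose that $f$ has no Levy cycle. If it does, suppose that the eigenvalues of the associated affine torus map lie outside the closed unit disc. Then $f$ is isotopic, relative to its postcritical set, to the subdivision map of a finite subdivision rule.
\end{corollary}

\begin{proof}
Such a map is isotopic to a smooth B\"ottcher expanding map, by the theorem of Bartholdi and Dudko \cite{BD} in the form given in \cite[Theorem 2.1]{FPP}. Apply Theorem \ref{fsr}.
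\end{proof}

A \emph{cellular Markov partition}, in the sense of \cite{BM}, is a pair of cell structures as above in which all closed cells are embedded, and are mapped homeomorphically. So the faces must be Jordan domains.

\begin{theorem}\label{cellular}
Let $f$ be an expanding Thurston map, and $Q$ a finite invariant set containing the postcritical set. There is a connected invariant graph containing $Q$ whose faces are Jordan domains. In particular, $f$ has a cellular Markov partition.
\end{theorem}

\begin{proof}
We may assume that $Q$ has at least three points. Take $G\supset Q$ from Theorem \ref{main}, with faces small enough to have shrinking pullbacks. Put $G_m=f^{-m}(G)$. These graphs increase with $m$. Their faces are discs, so they are connected.

First we arrange that the valence is at least two at every point of $Q$. The valence of $G_m$ at $q$ is the valence of $G$ at $f^m(q)$, multiplied by the local degree of $f^m$ at $q$. So, since we may replace $G$ by $G_m$, we need only consider a cycle in $Q$ which contains no critical point, and along which $G$ has valence one. Let $q$ be in this cycle, of period $p$, and let $\sigma$ be the local inverse of $f^p$ fixing $q$. Near $q$, all iterates of $\sigma$ are defined, and converge uniformly to $q$.

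Choose $x\in\bigcup_mG_m\setminus G$ very near $q$. Then $\sigma(x)\notin G$, and since $G$ ends at $q$, there is a small path from $x$ to $\sigma(x)$ avoiding $G$. For large $m$, the boundaries of the faces of $G_m$ whose closures meet this path contain an arc $\beta$ from $x$ to $\sigma(x)$, also avoiding $G$. Let $\alpha$ be a minimal subarc of $\beta$ with endpoints of the form $y$ and $\sigma^j(y)$, for some $j\ge1$. It exists because only finitely many $\sigma^j(\beta)$ meet $\beta$, and $\sigma$ has no periodic point on $\beta$.

By minimality, the arcs $\sigma^k(\alpha)$, $k\ge0$, are disjoint, except that $\sigma^k(\alpha)$ and $\sigma^{k+j}(\alpha)$ share an endpoint. Together with $q$ they form a union $R$ of $j$ arcs, which meet each other, and $G$, only at $q$. We have $f^p(R)\subset R\cup G_m$. So
\[G_m\cup R\cup f(R)\cup\dots\cup f^{p-1}(R)\]
is connected and invariant. Near each point of the cycle it is a star with $j+1$ arms. Away from the cycle it is a finite union of arcs in some $G_n$. So it is a graph. Treating each cycle in turn, we may assume that $G$ has valence at least two on $Q$.

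For each $q\in Q$, fix two arcs in $G$ starting at $q$ and otherwise disjoint. Suppose that a point $v$ separates two other points of $Q$ in $G_m$. Then they are separated by a simple closed curve in the union of $v$ and a face of $G_m$. For large $m$ this curve is very small, so one of the two points lies in a very small disc bounded by it. Both of the fixed arcs from that point must then pass through $v$, which is impossible. So, for large $m$, the set $Q$ lies in a single maximal subgraph $H$ of $G_m$ without cut points. The faces of $H$ are Jordan domains.

The closed faces of $H$ lift homeomorphically, since $H$ contains the postcritical set \cite[Lemma 5.12]{BM}. Each component of $G_m\setminus H$ lies in a face of $H$, and is attached to $H$ at one point. So each component of $G_{m+1}\setminus f^{-1}(H)$ is attached to $f^{-1}(H)$ at one point. The graph $H\subset G_{m+1}$ has no cut point, and contains $Q\subset f^{-1}(H)$, so it cannot meet such a component. Hence $H\subset f^{-1}(H)$. The set $Q$ and the branch points of $H$ form an invariant vertex set, and $H$ and $f^{-1}(H)$ define a cellular Markov partition.
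\end{proof}

\end{document}
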